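\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}

\title{Coulomb point particles in three dimensions: the Vlasov--Poisson limit for suitably chosen chaotic states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compare the motion of $N$ identical point particles in $\R^3$, under the exact Coulomb or Newton force, with the solution of the Vlasov--Poisson equation on an arbitrary interval $[0,T]$. There is no cut-off and no noise. For a regular initial density $f_0$ with algebraic tails, independent $f_0$-distributed particles are shown to follow the kinetic equation with probability at least $\exp(-N^{1-c})$. Consequently, chaos propagates for a sequence of initial states whose entropy relative to $f_0^{\otimes N}$ is $o(N)$. The proof has two parts: (a) a sub-Poissonian bound shows that the limit holds with probability tending to one if fewer than $N^{5/6}$ particles are removed by explicit local rules; (b) the removals are reproduced within the Newtonian dynamics by collisions with very fast particles. We do not prove that the unmodified dynamics converges with probability tending to one.
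\end{abstract}

\section{Introduction}
\subsection{The setup}

We consider $N$ point particles with coordinates $z_i=(x_i,v_i)\in\R^6$ which obey
\begin{equation}\label{Newton}
\dot x_i=v_i,\qquad \dot v_i=\frac1N\sum_{j\ne i}K(x_i-x_j),\qquad K(x)=\kappa\frac{x}{|x|^3}.
\end{equation}
Here $\kappa=1$ for charges and $\kappa=-1$ for gravitating masses. The expected mesoscopic description is the Vlasov--Poisson equation
\begin{equation}\label{VP}
\partial_tf_t+v\cdot\nabla_xf_t+E_t\cdot\nabla_vf_t=0,\qquad E_t=K*\varrho_t,\quad \varrho_t=\int f_t\,dv .
\end{equation}
To derive (\ref{VP}) from (\ref{Newton}) means to show that $\mu^N_t=N^{-1}\sum_i\delta_{z_i(t)}$ converges to $f_t$ for some class of initial states. The larger this class, the stronger the result.

For Lipschitz forces, all initial data with $\mu_0^N\to f_0$ are admissible \cite{BH,Dob}. With restrictions on the data, the limit is known for bounded forces \cite{JW}, for singularities $|x|^{-\alpha}$ with $\alpha<1$ \cite{HJ}, and for locally square-integrable forces \cite{BDJ}. Duerinckx and Jabin \cite{DJ} have recently gone slightly beyond the latter class, which settles the Coulomb case in the plane. Nam and Nguyen \cite{NN} treat all $\alpha<2$ in $\R^3$ in the presence of a vanishing noise, and they list the Coulomb case $\alpha=2$ as open.

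For the three-dimensional Coulomb force, the available results concern monokinetic solutions \cite{Ser}, the linearization around equilibrium \cite{DJeq}, particles with noise \cite{FW}, or a force cut off at small distances. The cut-off radius is $N^{-1/3+\epsilon}$ in \cite{LP}, and the smallest one reached so far is $N^{-5/12+\epsilon}$ \cite{FP}. At this radius, each particle is still expected to enter the cut-off region about $N^{1/6}$ times, so the trajectories obtained do not solve (\ref{Newton}). For a general smooth $f_0$, we know of no result in the literature which provides even one sequence of solutions of (\ref{Newton}) converging to $f_t$.

Our purpose is:
\begin{itemize}
\item to show that every solution of (\ref{VP}) in a class which includes Maxwellian and algebraic tails is a limit of solutions of (\ref{Newton}), for both signs and on any bounded time interval;
\item to show that, for algebraic tails, the initial data of such solutions are numerous enough to carry an entropically chaotic state;
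\item to derive (\ref{VP}) for typical independent data under a regularization which keeps the force intact and removes a vanishing fraction of the particles.
\end{itemize}

\subsection{The overview of the results}

Let ${\rm d}$ be the bounded Lipschitz distance between finite measures on $\R^6$. Given $f_0$ and $T$, let $G_N$ be the set of initial data for which (\ref{Newton}) has a collision-free solution on $[0,T]$ with
\begin{equation}\label{GN}
\sup_{t\le T}{\rm d}(\mu_t^N,f_t)<N^{-1/7}.
\end{equation}
This set is open and symmetric. Our main result, Theorem \ref{main}, gives
\[
f_0^{\otimes N}(G_N)\ge\exp(-N^{1-c}),\qquad c=10^{-5},
\]
for $f_0$ obeying (\ref{A}) and (\ref{B}) below. More generally, it gives the large deviation lower bound at a solution of (\ref{VP}), with the relative entropy of its initial value as the rate. The propagation of chaos is deduced in Corollary \ref{chaos}.

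Our sub-Poissonian bound is similar in spirit to that used by Berns, Kondratiev, Kozitsky and Kutoviy \cite{BKKK} for hopping particles. There one propagates a pointwise bound by the correlation function of a Poisson state, pays for the interaction by enlarging the activity, and sums the integrals over additional particles into a Lebesgue--Poisson exponent. We cannot propagate such a bound for (\ref{Newton}) itself. In Section \ref{S3}, we introduce a dynamics in which groups of particles in dangerous positions are removed. For its suitably weighted law, the sub-Poissonian bound is exactly preserved by the flow, and each removal costs the Poisson weight of the removed group, see Lemma \ref{subP}. An improbable group cannot act twice, because it leaves the system. This yields the Vlasov limit in Theorem \ref{removal}.

In Section \ref{S4}, we return to (\ref{Newton}). For each particle which should be removed, we add a fast particle which knocks it away at the right moment. The aims are found by Brouwer's theorem. There are $O(N^{5/6-\sigma/2})$ added particles, with $\sigma>0$, and each costs $N^{1/6+o(1)}$ in entropy. The total cost is thus $o(N)$.

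Several tools are borrowed. The weight (\ref{Y}) is a pathwise form of the relative entropy method \cite{Yau,JW}. The factor $\sqrt{\log N}$ in the Gronwall argument comes from \cite{LP}. The splitting into clusters over short times goes back to Sinai \cite{Sin}. The construction of orbits with prescribed near-collisions is familiar in celestial mechanics, cf. \cite{BM}, and the trace estimate in the Appendix is a standard way of bounding the growth of volumes \cite{Tem}.

Let us state the limitations. The configurations in $G_N$ which we construct contain a vanishing fraction of particles with speeds $\exp(N^{1/6+o(1)})$, chosen as a function of the other particles. Their energy per particle diverges, and this is why the probability bound needs algebraic tails. It remains open whether $G_N$ contains configurations of bounded energy per particle. The stronger conjecture that $f_0^{\otimes N}(G_N)\to1$ remains open as well.

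\section{The basic notions}

We fix $\kappa$ and $T$, and take $T$ to be an integer without loss of generality. The letter $C$ denotes constants independent of $N$. All statements are meant for sufficiently large $N$.

\subsection{The kinetic equation}

Throughout, $f_0\in C^1(\R^6)$ is a positive probability density such that
\begin{equation}\label{A}
f_0(z)\le C(1+|z|)^{-30},\qquad |\nabla\log f_0|^2\le C(1+|\log f_0|).
\end{equation}
Only in Subsection \ref{S42} do we use the additional condition
\begin{equation}\label{B}
f_0(z)\ge C^{-1}(1+|z|)^{-C}.
\end{equation}
Gaussian densities obey (\ref{A}). Both conditions hold for $e^{h(z)}(1+|z|^2)^{-q}$ with $q\ge15$ and with $h$, $\nabla h$ bounded. By (\ref{A}), the following known result applies, see \cite{Pf,LPe,Ho}.

\begin{proposition}
Let $0\le f_0\in C^1(\R^6)$ and $f_0+|\nabla f_0|\le C(1+|z|)^{-29}$. Then, for either sign, (\ref{VP}) has a global classical solution for which $E$ and $\nabla_xE$ are continuous and bounded on $[0,T]\times\R^3$.
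\end{proposition}

The characteristic flow $\Phi_t$ is then bi-Lipschitz, uniformly in $t\le T$, and $f_t\circ\Phi_t=f_0$. Hence $f_t\le C(1+|z|)^{-30}$, and $\varrho_t$ is bounded. Choose $c_0$ such that $c_0-\log f_0\ge1$. By (\ref{A}), the functions $(c_0-\log f_t)^{1/2}$ are uniformly Lipschitz. It follows that
\begin{equation}\label{loglip}
\log f_t(\bar z)-\log f_t(z)\le C\sqrt{\log N}\,|z-\bar z|
\end{equation}
whenever $f_t(\bar z)\ge N^{-C}$ and $|z-\bar z|\le C$.

\subsection{The scales and sparse configurations}

Set $\sigma=10^{-4}$, $\vartheta=5/6-\sigma/2$, and
\begin{gather*}
S=N^{1/6+\sigma},\qquad \tau=\lceil N^{5/6}\rceil/N,\qquad \delta=N^{-3/7},\qquad u=N^{-1/10},\\
a=\Big(\frac{\log N}{N}\Big)^{1/3},\qquad r=\Big(\frac{\log N}{SN^2}\Big)^{1/3},\qquad L=\lceil A\log N\rceil .
\end{gather*}
Note that $2N^{-3/4}\le r\ll\delta\ll a$. Since $\varrho_t$ is bounded, we can fix the constant $A$ so large that
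\begin{equation}\label{crowd}
\frac{(eN)^L}{L!}\,f_t^{\otimes L}\big\{{\rm diam}\{x_1,\dots,x_L\}\le4a\big\}
\le eN\Big(\frac{C\log N}{L-1}\Big)^{L-1}\le N^{-2}.
\end{equation}

A family of at most $N$ points $x_j\in\R^3$ is called \emph{sparse} if every ball of radius $a$ contains fewer than $L$ of them. A ball of radius $R\ge a$ then contains at most $CNR^3$ points. Write $|x|_a=\max\{|x|,a\}$. Summation over dyadic shells gives, for a sparse family and all $x$,
\begin{equation}\label{sums}
\frac1N\sum_j|x-x_j|_a^{-2}\le C,\qquad \frac1N\sum_j|x-x_j|_a^{-3}\le C\log N .
\end{equation}
The kernel $K_a(x)=\kappa x|x|_a^{-3}$ satisfies
\begin{equation}\label{Ka}
\begin{gathered}
|K(x)-K_a(x)|\le|x|^{-2}\mathbb{I}_{\{|x|<a\}},\\
|K_a(x)-K_a(y)|\le C|x-y|\big(|x|_a^{-3}+|y|_a^{-3}\big).
\end{gathered}
\end{equation}
The second bound holds also with $a=0$.

Let $z_1(0),\dots,z_N(0)$ be independent with density $f_0$, and put $\bar z_i(t)=\Phi_t(z_i(0))$.

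\begin{lemma}\label{iid}
With probability tending to one, the following hold:
\begin{itemize}
\item[(a)] $|z_i(0)|\le N^{1/20}$, $f_0(z_i(0))\ge N^{-2}$, and $|x_i(0)-x_j(0)|>r$ for all $i\ne j$;
\item[(b)] the family $\{\bar x_i(t)\}$ is sparse for all $t\le T$;
\item[(c)] $\sum_i\int_0^T\big|N^{-1}\sum_jK_a(\bar x_i-\bar x_j)-E_t(\bar x_i)\big|\,dt\le N^{3/4}$;
\item[(d)] $\sup_{t\le T}{\rm d}(N^{-1}\sum_i\delta_{\bar z_i(t)},f_t)\le N^{-1/6}\log N$.
\end{itemize}
\end{lemma}

\begin{proof}
The three properties in (a) fail with probabilities at most $CN^{1-24/20}$, $N^{-1/2}\int f_0^{1/4}$, and $CN^2r^3$, respectively.

By (\ref{crowd}), with probability $1-O(1/N)$ no $L$ of the points $\bar x_i(t)$ have diameter at most $4a$ at any time $t\in N^{-1}\mathbb{Z}\cap[0,T]$. Given (a), the points move by less than $a$ between these times. This proves (b).

Conditionally on $\bar z_i$, the expression under the modulus in (c) has mean $O(a)$ and variance $O(1/(Na))$. The left-hand side of (c) thus has expectation $O(Na)$, and Markov's inequality applies.

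At $t=0$, the distance in (d) has expectation $O(N^{-1/6})$, as for any law on $\R^6$ with a finite second moment \cite{FG}. Since $\Phi_t$ is uniformly Lipschitz, (d) follows.
\end{proof}

\section{Dynamics with removal}\label{S3}
\subsection{The rules}

We say that $z_1$ and $z_2$ are \emph{linked} if
\[
\min_{0\le s\le\tau}|x_1-x_2+s(v_1-v_2)|\le2\delta .
\]
At each \emph{grid time} $t\in N^{-1}\mathbb{Z}\cap[0,T]$, we go in a fixed order through the rules below and through all sets $B\subset\{1,\dots,N\}$ of the indicated size. If all particles of $B$ are still present, a \emph{trial} is performed: they are removed together with probability $p(z_B)$, using an independent coin.
\begin{itemize}
\item[(R1)] $|B|=2$ and $p(z_1,z_2)=\min\{1,r^3|x_1-x_2|^{-3}\}$.
\item[(R2)] $|B|=L$, and $p=1$ if the positions have diameter at most $4a$.
\item[(R3)] $t\in\tau\mathbb{Z}$, $|B|=2$, and $p=1$ if the pair is linked and $|v_1-v_2|\le u$.
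\item[(R4)] $t\in\tau\mathbb{Z}$, $|B|=17$, and $p=1$ if the graph of links on $B$ is connected.
\end{itemize}
In (R2)--(R4), $p=0$ otherwise. Between grid times, the particles present obey (\ref{Newton}), with the sum taken over those present and with the same factor $1/N$. The process is \emph{halted} if, after the trials at a grid time, a particle present has speed above $2N^{1/20}$.

We write $t_i\le\infty$ for the removal time of particle $i$, and $m_t$ for the number of $i$ with $t_i\le t$. We also set
\[
k_{ij}(t)=\frac{1}{N|x_i(t)-x_j(t)|^{3}}\quad\text{if $i\ne j$ are both present},\qquad k_{ij}(t)=0\quad\text{otherwise}.
\]

\begin{lemma}\label{step}
Until it is halted, the process is well defined and the positions are sparse between grid times. During each step, the mutual distances stay above half of their values at its beginning, and hence above $r/2$.
\end{lemma}

\begin{proof}
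After the trials, all distances exceed $r$, and each ball of radius $2a$ contains fewer than $L$ particles. As long as no particle has moved by $r/4$, the stated properties hold. By (\ref{sums}), the forces are then at most $4L/(Nr^2)+C\le N^{2/3}$. Within time $1/N$, the displacements are thus at most $3N^{-19/20}<r/4$.
\end{proof}

\begin{lemma}\label{loads}
With probability tending to one, for all $t\le T$ up to the halting time,
\begin{equation}\label{load}
\max_i\sum_j\int_0^tk_{ij}\,ds\le CS,\qquad \sum_{i,j}\int_0^tk_{ij}\,ds\le CS(m_t+1).
\end{equation}
\end{lemma}

\begin{proof}
Consider a sequence of trials with conditional probabilities $p_l$ and outcomes $\epsilon_l\in\{0,1\}$. Since $1-p(1-e^{-1})\le e^{-p/2}$, the process $\exp\sum_{l\le n}(p_l/2-\epsilon_l)$ is a supermartingale. With probability at least $1-N^{-2}$, we therefore have
\[
\sum_{l\le n}p_l\le2\sum_{l\le n}\epsilon_l+4\log N\qquad\text{for all }n .
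\]
We apply this to the trials of type (R1) which involve a given $i$, of which at most one succeeds, and also to all trials of type (R1). If $i,j$ are present on $(t,t+1/N)$, then their trial at time $t$ was performed, with $p=r^3|x_i-x_j|^{-3}$. By Lemma \ref{step}, the integral of $k_{ij}$ over this step is at most $8p/(N^2r^3)=8Sp/\log N$. Summation yields (\ref{load}).
\end{proof}

\subsection{The sub-Poissonian bound}

We weight the law of the process by
\begin{equation}\label{Y}
Y_t=e^{m_t}\prod_{i=1}^N\frac{f_{t\wedge t_i}(z_i(t\wedge t_i))}{f_0(z_i(0))},
\end{equation}
with $Y_t=0$ after the halting time.

\begin{lemma}\label{subP}
At every grid time, $\mathbb{E}Y_t\le e^{M_0}$, where $M_0=CN(\log N)^2/S$.
\end{lemma}

\begin{proof}
Let $D$ be the set of particles present. We show by induction over the trials and the flow steps that there are numbers $c(I)\ge0$ such that
\begin{equation}\label{dom}
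\mathbb{E}\big[Y\,\mathbb{I}_{\{D=I\}}\varphi(z_I)\big]\le c(I)\int\varphi(z_I)\prod_{i\in I}f_t(z_i)\,dz_I
\end{equation}
for all $I\subset\{1,\dots,N\}$ and $\varphi\ge0$. Here $Y$ is the current value of the weight. Initially, $c(I)=1$ for the full set and $c(I)=0$ otherwise.

A flow step from $t$ to $t'$ acts on $z_I$ by a map $\Psi$, which on its domain is injective and volume preserving. It multiplies $Y$ by $f_{t'}^{\otimes I}(\Psi z_I)/f_t^{\otimes I}(z_I)$. After a change of variables, we see that (\ref{dom}) holds at $t'$ with the same $c(I)$. Halting only decreases the left-hand side.

Now consider a trial with the set $B$. Its failure has probability at most one and changes nothing. Its success multiplies $Y$ by $e^{|B|}$, and $z_B$ is then integrated out. Thus (\ref{dom}) holds with
\[
c'(I)=c(I)+\mathbb{I}_{\{I\cap B=\emptyset\}}\,\omega\,c(I\cup B),\qquad \omega=e^{|B|}\int p\,f_t^{\otimes B}\,dz_B .
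\]
The sum $\sum_Ic(I)$ grows by a factor of at most $1+\omega$. Therefore,
\begin{equation}\label{LPexp}
\log\mathbb{E}Y_t\le\sum_{\text{grid times }s}\ \sum_{\text{rules}}\frac{(eN)^l}{l!}\int p\,f_s^{\otimes l}\,dz_1\cdots dz_l ,
\end{equation}
where $l$ is the size of the sets in the rule. The inner sum is an integral against the Lebesgue--Poisson measure with the enlarged activity $eNf_s$.

It remains to estimate the four contributions. For (R1), the integral is at most $Cr^3\log N$, which gives $CN^3r^3\log N=CN(\log N)^2/S$. By (\ref{crowd}), rule (R2) gives $O(1/N)$.

For given $z_1$ and $v_2$, the set of $x_2$ for which the pair is linked has volume at most $C\delta^2(\delta+\tau|v_1-v_2|)$. As $\delta\le\tau u$, rule (R3) gives at most $CN^2\delta^2u^4\le N^{3/4}$.

For (R4), we sum over spanning trees and integrate the positions from the leaves to the root. Each edge gives a factor $C\delta^2\tau(1+|v_i|)(1+|v_j|)$, and each vertex has at most $16$ edges. Since $f_s\le C(1+|x|)^{-4}(1+|v|)^{-26}$, the remaining integrals converge. The contribution is at most $C\tau^{-1}N(N\delta^2\tau)^{16}\le CN^{11/14}$.
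\end{proof}

\subsection{The Vlasov limit}

\begin{theorem}\label{removal}
Let $f_0$ obey (\ref{A}), and let the initial data be independent with density $f_0$. With probability tending to one, the process is not halted, the conclusions of Lemmas \ref{iid} and \ref{loads} hold, and
\begin{equation}\label{limit}
m_T\le N^\vartheta,\qquad \sup_{t\le T}{\rm d}\Big(\frac1N\sum_{i:\,t_i>t}\delta_{z_i(t)},f_t\Big)\le N^{-0.16}.
\end{equation}
\end{theorem}

Realizations with all these properties will be called \emph{regular}.

\begin{proof}
By Lemma \ref{subP} and Markov's inequality, with probability tending to one we have $\log Y_t\le2M_0$ at all grid times. We work on the intersection of this event with those of Lemmas \ref{iid} and \ref{loads}.

Let $I$ be a time interval before halting during which $i$ is present. By (\ref{Ka}), (\ref{load}), sparseness, and H\"older's inequality,
\begin{equation}\label{near}
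\frac1N\int_I\sum_{j\ne i\text{ present}}|(K-K_a)(x_i-x_j)|\,dt\le CS^{2/3}\Big(\frac{L|I|}{N}\Big)^{1/3}\le N^{-0.22}|I|^{1/3}.
\end{equation}
Together with (\ref{sums}), this gives $|v_i(t)-v_i(0)|\le C$. Hence the process is never halted, and $|z_i-\bar z_i|\le C$. Put
\[
P(t)=\sum_i|x_i-\bar x_i|(t\wedge t_i),\qquad U(t)=\sum_i|v_i-\bar v_i|(t\wedge t_i),
\]
and $W(t)=\sup_{s\le t}(\sqrt{\log N}\,P(s)+U(s))$. Since $f_0(z_i(0))=f_s(\bar z_i(s))$ for all $s$, it follows from (\ref{Y}) and (\ref{loglip}) that
\begin{equation}\label{mt}
m_t\le2M_0+C\sqrt{\log N}\,W(t).
\end{equation}

For a particle $i$ which is present, the derivative of $v_i-\bar v_i$ equals
\begin{align*}
&\frac1N\sum_{j\ne i\text{ present}}(K-K_a)(x_i-x_j)
+\frac1N\sum_{j\text{ present}}\big[K_a(x_i-x_j)-K_a(\bar x_i-\bar x_j)\big]\\
&\quad-\frac1N\sum_{j\text{ removed}}K_a(\bar x_i-\bar x_j)
+\Big[\frac1N\sum_jK_a(\bar x_i-\bar x_j)-E_t(\bar x_i)\Big].
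\end{align*}
We sum the moduli over $i$. By (\ref{Ka}) and (\ref{sums}), applied to both families of positions, the second term gives at most $CP\log N$ and the third at most $Cm_t$. The other two are controlled by (\ref{near}) and Lemma \ref{iid}(c). Thus
\[
U(t)\le CN^{0.78}+C\int_0^t(P\log N+m_s)\,ds,\qquad P(t)\le\int_0^tU\,ds .
\]
With (\ref{mt}), this gives $W(t)\le CM_0+C\sqrt{\log N}\int_0^tW\,ds$. By Gronwall's inequality, both $W(T)$ and $m_T$ are at most $M_0e^{C\sqrt{\log N}}\le N^\vartheta$. The distance in (\ref{limit}) exceeds that in Lemma \ref{iid}(d) by at most $(W(T)+m_T)/N$, which completes the proof.
\end{proof}

\subsection{The growth of perturbations}

The bound (\ref{load}) alone would allow perturbations to grow at rate $S$. Since about $N/S$ particles are removed, the entropy cost in Section \ref{S4} would then not be $o(N)$. Rules (R3) and (R4) serve to lower this rate.

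\begin{lemma}\label{stab}
For a regular realization, a constant $C_0$, and $\varepsilon>0$, let
\[
\ddot w_i=C_0\sum_jk_{ij}(w_i+w_j),\qquad w_i(0)=0,\quad\dot w_i(0)=\varepsilon .
\]
Then $w_i+\dot w_i\le\varepsilon\exp(CN^{1/6}\log N)$ on $[0,T]$.
\end{lemma}

\begin{proof}
Fix a window $[t',t'']$ with $t'\in\tau\mathbb{Z}$ and $t''=(t'+\tau)\wedge T$. Suppose that $i,j$ are present at a time $t$ in this window and that $|x_i(t)-x_j(t)|\le\delta$. Then their distance is at most $CN^{1/20}\tau$ on $[t',t]$. By (\ref{sums}), the field $N^{-1}\sum_{l\text{ present}}K_a(\cdot-x_l)$ has Lipschitz constant $C\log N$. In view of (\ref{near}), the relative velocity changes on $[t',t]$ by at most
\[
CN^{1/20}\tau^2\log N+2N^{-0.22}\tau^{1/3}\le N^{-0.27}\le\delta/\tau .
\]
The relative position thus stays within $\delta$ of free motion, and so the pair is linked at $t'$. By (R3), its relative speed at $t'$ exceeds $u$. Hence $t$ lies in an interval $I_{ij}$ of length at most $4\delta/u\le N^{-0.3}$, which is determined at time $t'$.

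By (R4), the components of the graph of links among the survivors at $t'$ have at most $16$ vertices. We regard absent particles as one-point components. Fix a component. Its intervals $I_{ij}$ cut the window into at most $241$ pieces. Each piece either is \emph{short}, of length at most $N^{-0.3}$, or has no distance at most $\delta$ involving a member of the component in its interior.

The functions $w_i$ and $\dot w_i$ are nonnegative and nondecreasing. Let $X$ and $V$ be the maxima of $w_i$ and $\tau\dot w_i$ over the component, and let $H=\max_i(w_i+\tau\dot w_i)$ over all particles. For each $i$, the sum of $k_{ij}$ over $j$ at distance more than $\delta$ is at most
\[
L/(N\delta^3)+C\log N\le CN^{2/7}\log N .
\]
Over the window, these terms add at most $N^{-1/25}H(t'')$ to $V$. By (\ref{load}), on a piece $[s,s']$ we thus have
\begin{align*}
X(s')&\le X(s)+\tau^{-1}(s'-s)V(s'),\\
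V(s')&\le V(s)+N^{-1/25}H(t'')+CS\tau X(s'),
\end{align*}
where the last term occurs only for short pieces. For these, $CS(s'-s)\le1/2$. In both cases, it follows that
\[
(X+V)(s')\le CN^\sigma\big[(X+V)(s)+N^{-1/25}H(t'')\big].
\]
We iterate this and take the maximum over the components, which gives
\[
H(t'')\le CN^{241\sigma}\big[H(t')+N^{-1/25}H(t'')\big].
\]
As $241\sigma<1/25$, we obtain $H(t'')\le NH(t')$. There are at most $CN^{1/6}$ windows, and the claim follows.
\end{proof}

\section{Newtonian dynamics}\label{S4}
\subsection{The realization of removals}

Set
\[
Q=\exp\big(N^{1/6}(\log N)^2\big).
\]
Every fixed power of $N$, as well as the growth factor in Lemma \ref{stab}, is $Q^{o(1)}$. In this subsection, we consider (\ref{Newton}) for $N+M$ particles, with the factor $1/N$ unchanged.

\begin{theorem}\label{real}
Let a regular realization $(z_i^*,t_i)_{i\le N}$ and an integer $M\in[N^\vartheta,2N^\vartheta]$ be given. There is a set of initial data for $M$ additional particles, contained in $\{|z|<Q^4\}^M$ and of Lebesgue measure at least $Q^{-CM}$, with the following property. For these data, together with $z_i(0)=z_i^*(0)$, $i\le N$, Newton's equations have a collision-free solution on $[0,T]$, and
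\begin{equation}\label{shadow}
|z_i(t)-z_i^*(t)|\le Q^{-1/2},\qquad i\le N,\quad t\le t_i\wedge T .
\end{equation}
\end{theorem}

\begin{proof}
By removing further particles at time $T$, we may assume that the set $J$ of removed particles has exactly $M$ elements. To each $j\in J$ we assign one additional particle, its \emph{projectile}. Write $z_j^*(t_j)=(X_j,V_j)$. Recall that $|z_i^*|\le CN^{1/20}$, and that $|x_i^*-x_l^*|\ge N^{-3/4}$ on $[0,t_i\wedge t_l\wedge T]$.

\smallskip\noindent{\it Step 1: the directions.}
There are orthonormal pairs $(e_j,n_j)$, $j\in J$, such that for all $g\in\{e_j,n_j\}$, $g'\in\{e_l,n_l\}$ and $s,s'\in\R$,
\begin{align}
|X_j+sg-X_l-s'g'|&\ge N^{-3}\max\{|X_j-X_l|,|s|,|s'|\},\label{dir1}\\
|X_j+sg-x_i^*(t_j)|&\ge N^{-3}\max\{|X_j-x_i^*(t_j)|,|s|\}.\label{dir2}
\end{align}
Here $l\in J\setminus\{j\}$, and $i\ne j$ is such that $t_i\ge t_j$. Indeed, (\ref{dir1}) follows from $|\det(\nu,g,g')|\ge N^{-3}$, where $\nu$ is a fixed unit vector parallel to $X_j-X_l$. Likewise, (\ref{dir2}) follows from $|\nu\times g|\ge N^{-3}$, with $\nu$ parallel to $X_j-x_i^*(t_j)$. For independent uniformly distributed pairs, each of these $O(N^2)$ conditions fails with probability $O(N^{-3})$.

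\smallskip\noindent{\it Step 2: an auxiliary motion.}
Let $\alpha_j=(\alpha_j',\alpha_j'')$ range over the closed ball of radius $Q^{-1/3}$ in $\R^6$, and let $\mathcal{A}$ be the product of these balls. Projectile $j$ starts with velocity $V_j+Q^3e_j+\alpha_j''$, at the point from which free motion would bring it to $X_j-e_j/N+\alpha_j'$ at time $t_j$. The map from $\alpha$ to the initial data is affine and volume preserving, and its values lie in $\{|z|<Q^4\}^M$.

Set $\beta=2/(NQ^4)$, and let $\mathcal{B}$ be the product of the closed balls of radius $Q^{-6}$ centered at $(-e_j/N-\kappa\beta n_j,\,Q^3e_j)$. For $(\alpha,b)\in\mathcal{A}\times\mathcal{B}$, we let all $N+M$ particles obey Newton's equations, except that at time $t_j$ the state of projectile $j$ is \emph{reset} to $z_j(t_j)+b_j$.

A particle $i\le N$ is called \emph{slow} until $t_i$ and \emph{fast} afterwards. Projectiles are always fast. Each fast particle has a parameter $s$ and a model position, given by
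\[
\begin{array}{lll}
X_j+sn_j,& s=Q(t-t_j),&\text{for particle }j\in J,\\[.1cm]
X_j+se_j,& s=Q^3(t-t_j)-1/N,&\text{for its projectile.}
\end{array}
\]
For $t\ge t_j$, these two form a \emph{colliding pair}. Let $y_j$ be the position of the projectile minus $x_j$. With the parameter $s$ of the projectile, put $y_j^0=se_j-\kappa\beta n_j$.

We claim that on $[0,T]$:
\begin{itemize}
\item[(i)] each slow particle is within $Q^{-1/4}$ of $x_i^*$;
\item[(ii)] each fast particle is within $Q^{-1/4}(1+|s|)$ of its model position;
\item[(iii)] $|y_j-y_j^0|\le Q^{-1/4}|y_j^0|$ for each colliding pair.
\end{itemize}
We assume (i)--(iii) up to some time and show that they then hold with $CQ^{-1/3}$ in place of $Q^{-1/4}$. The improved bounds hold initially and are preserved by the resets, so the claim will follow by continuity.

\smallskip\noindent{\it Step 3: the pairs which do not collide.}
Consider a fast particle with index $j$ and parameter $s$, and another particle which does not form a colliding pair with it. Their distance is at least
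\begin{equation}\label{sep}
N^{-5}(1+|s|).
\end{equation}
To see this, we distinguish three cases. In each of them, the errors allowed by (i) and (ii) are negligible.

If the other particle is fast, with index $l\ne j$, we use (\ref{dir1}). The maximum there is at least $N^{-3/4}$: either $t_j=t_l$, or $|t_j-t_l|\ge1/N$ and then one of $|s|,|s'|$ exceeds $1$.

If it is a slow particle $i\ne j$, the bound is clear for $|s|\ge N$. For $|s|<N$, we have $|t-t_j|\le2N/Q$. Since removal times lie on the grid, $t_i\ge t_j$, and (\ref{dir2}) applies.

The last case is that of projectile $j$ and particle $j$ before $t_j$. Then $s\le-1/N$ and $|x_j^*(t)-X_j|\le|s|/2$, which again gives (\ref{sep}).

As $ds/dt\ge Q$, such pairs exert on any particle a total force of at most $N^{11}$, and the time integral of its modulus is at most $\varepsilon:=N^{11}/Q$. By (\ref{Ka}) with $a=0$, the errors $\xi_i=x_i-x_i^*$ of the slow particles obey
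\[
|\dot\xi_i(t)|\le\varepsilon+C\int_0^t\sum_lk_{il}\,(|\xi_i|+|\xi_l|)\,dt' ,
\]
where $k_{il}$ refers to the given realization. Comparison with Lemma \ref{stab} yields (\ref{shadow}), which improves (i). Before its reset, a projectile deviates from free motion by $O(\varepsilon)$ in phase space. This improves (ii) for it.

\smallskip\noindent{\it Step 4: the colliding pairs.}
We drop the index on $y$ and use the parameter $s\in[-1/N,TQ^3]$ of the projectile as the variable. Then
\[
\frac{d^2y}{ds^2}=Q^{-6}\Big(\frac2NK(y)+O(N^{11})\Big).
\]
Integrating twice and using (iii) and the definition of $\mathcal{B}$, we get
\[
|y-y^0|\le CQ^{-6}\Big(1+N^{11}(s+1/N)^2+\frac1N\int_{-1/N}^s\frac{(s-s')\,ds'}{s'^2+\beta^2}\Big).
\]
The integral is at most $\pi|s|/\beta+C\log Q$. Since $|y^0|\ge\max\{|s|,\beta\}$ and $|s|\le TQ^3$, it follows that $|y-y^0|\le Q^{-1}|y^0|$. This improves (iii).

Direct integration gives
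\[
\frac1{NQ^3}\int_{\R}K(-y^0)\,ds=\frac{2n_j}{NQ^3\beta}=Qn_j,\qquad
\frac1{NQ^3}\int_{\R}|K(y^0)|\,ds=\frac{\pi Q}2 .
\]
The range $|s|\ge1/N$ contributes $O(Q^{-3})$ to these expressions, and replacing $y^0$ by $y$ changes the impulse by $O(1)$. Thus $v_j=O(Q)$ during an initial interval of length $2/(NQ^3)$, and $v_j=Qn_j+O(N)$ afterwards. Consequently,
\[
|x_j(t)-X_j-Q(t-t_j)n_j|\le2Q^{-1/2}\big(1+Q(t-t_j)\big).
\]
This improves (ii) for particle $j$, and also for its projectile, which is located at $x_j+y$. The claim of Step 2 is proved. In particular, the auxiliary motion has no collisions, depends continuously on $(\alpha,b)$, and obeys (\ref{shadow}).

\smallskip\noindent{\it Step 5: the elimination of resets.}
Fix $b\in\mathcal{B}$. Let $\Theta_j(\alpha)$ be the state of projectile $j$ just before its reset minus its state just after. By Step 3, $\Theta_j(\alpha)=\alpha_j+O(Q^{-1/2})$. Thus $\alpha\mapsto\alpha-\Theta(\alpha)$ maps $\mathcal{A}$ continuously into itself. By Brouwer's theorem, $\Theta$ has a zero, and there the auxiliary motion solves Newton's equations.

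On the open set of $\alpha$ for which Newton's equations have a collision-free solution on $[0,T]$, let $F_j(\alpha)$ be the state of projectile $j$ at time $t_j$ minus $z_j(t_j)$. The map $F=(F_j)_{j\in J}$ is smooth. Put $\mathcal{G}=\mathcal{A}\cap F^{-1}(\mathcal{B})$. We have just shown that $F(\mathcal{G})=\mathcal{B}$. For $\alpha\in\mathcal{G}$, the solution coincides with the auxiliary motion for $b=F(\alpha)$, and so it obeys all the above estimates. In the Appendix, we deduce from them that
\begin{equation}\label{jac}
|\det DF(\alpha)|\le Q^{CM},\qquad\alpha\in\mathcal{G}.
\end{equation}
The area formula now gives $Q^{-37M}\le|\mathcal{B}|\le Q^{CM}|\mathcal{G}|$, which completes the proof.
\end{proof}

\subsection{The evolution of states}\label{S42}

Write $H(f|g)=\int f\log(f/g)$, and recall the definition of $G_N$ in (\ref{GN}).

\begin{theorem}\label{main}
Let $\kappa=\pm1$ and $T>0$, and let $f_0$ obey (\ref{A}). Let $g$ be a $C^1$ probability density obeying (\ref{A}) and (\ref{B}). Then, with $c=10^{-5}$ and for all sufficiently large $N$,
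\[
g^{\otimes N}(G_N)\ge\exp\big(-NH(f_0|g)-N^{1-c}\big).
\]
In particular, $G_N$ is not empty. If $f_0$ itself obeys (\ref{B}), then $f_0^{\otimes N}(G_N)\ge\exp(-N^{1-c})$.
\end{theorem}

\begin{proof}
We prove the bound for $n$ particles. Put $M=\lceil n^\vartheta\rceil$, $N=n-M$, and $\gamma=(N/n)^{1/2}$, so that $1-\gamma\le M/N$. Let $\mathcal{W}$ be the open set of initial data of $n$ particles with the following two properties. The last $M$ points lie in $\{|z|<Q^4\}$. The solution of Newton's equations with the factor $1/N$ is collision-free on $[0,T]$, and its normalized empirical measure stays at distance less than $2N^{-0.16}$ from $f_t$.

By (\ref{limit}) and (\ref{shadow}), the data constructed in Theorem \ref{real} belong to $\mathcal{W}$. Hence, for $(z_1,\dots,z_N)$ in a set of $f_0^{\otimes N}$-measure tending to one, Lemma \ref{iid}(a) holds and the section of $\mathcal{W}$ has volume at least $Q^{-CM}$. The function $\log(f_0/g)$ has finite variance under $f_0$. By Chebyshev's inequality, we may therefore also assume on this set that
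\begin{equation}\label{lln}
\sum_{i\le N}\log\frac{f_0(z_i)}{g(z_i)}\le NH(f_0|g)+N^{0.9}.
\end{equation}

Let $\Gamma(x,v)=(x,\gamma v)$. If the $z_i(t)$ solve Newton's equations with the factor $1/N$, then the $\Gamma z_i(\gamma t)$ solve them with the factor $1/n$. The push-forward by $\Gamma$ does not increase ${\rm d}$. Moreover, ${\rm d}(\Gamma_\#f_{\gamma t},f_t)\le C(1-\gamma)$, because $E$ is bounded and $f_t$ has a bounded first moment. Thus $\Gamma$, applied to each particle, maps $\mathcal{W}$ into $G_n$, and
\[
g^{\otimes n}(G_n)\ge\gamma^{3n}\int_{\mathcal{W}}\prod_{i\le n}g(\Gamma z_i)\,dz_1\cdots dz_n .
\]
Here $\gamma^{3n}\ge e^{-CM}$. By (\ref{B}), each of the last $M$ factors is at least $Q^{-C}$. Since $|z_i|\le N^{1/20}$ for $i\le N$, the bound (\ref{loglip}) for $g$ gives
\[
\prod_{i\le N}\frac{g(\Gamma z_i)}{g(z_i)}\ge\exp\big(-CMN^{1/20}\sqrt{\log N}\big)\ge\exp(-N^{0.9}).
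\]
With (\ref{lln}) and Fubini's theorem, we arrive at
\[
g^{\otimes n}(G_n)\ge\tfrac12\,Q^{-CM}\exp\big(-NH(f_0|g)-2N^{0.9}\big).
\]
It remains to note that $M\log Q\le2N^{1-\sigma/2}(\log N)^2$ and $c<\sigma/2$.
\end{proof}

\begin{corollary}\label{chaos}
Let $f_0$ obey (\ref{A}) and (\ref{B}), and let $\kappa=\pm1$ and $T>0$. For large $N$, there are symmetric probability densities $F^N_0\le\exp(N^{1-c})f_0^{\otimes N}$ with the following properties.
\begin{itemize}
\item[(a)] $H(F_0^N|f_0^{\otimes N})\le N^{1-c}$, and the $k$-particle marginals satisfy
\[
\|F_0^{N,k}-f_0^{\otimes k}\|_{L^1}^2\le4kN^{-c}.
\]
\item[(b)] For $F^N_0$-almost all data, (\ref{Newton}) has a collision-free solution on $[0,T]$ which obeys (\ref{GN}).
\item[(c)] For all $k$ and $t\le T$, the marginals $F_t^{N,k}$ of the evolved state converge weakly to $f_t^{\otimes k}$.
\end{itemize}
\end{corollary}

\begin{proof}
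Let $F^N_0$ be $f_0^{\otimes N}$ conditioned on $G_N$. Then (b) holds by definition, and Theorem \ref{main} gives the bounds on the density and the entropy. By superadditivity, $H(F_0^{N,k}|f_0^{\otimes k})\le N^{1-c}/\lfloor N/k\rfloor$, so (a) follows from Pinsker's inequality. Finally, $F_t^{N,k}$ differs from $\mathbb{E}(\mu_t^N)^{\otimes k}$ by $O(k^2/N)$ in total variation. Hence (b) implies (c).
\end{proof}

\appendix
\section{Proof of (\ref{jac})}

Fix $\alpha\in\mathcal{G}$, and let $l,l'$ run over all $N+M$ particles. If $l$ is a particle $j\in J$ or its projectile, put
\[
\lambda_l(t)=N^{1/6}+Q^3/|y_j^0(t)|,\qquad t\in[0,T].
\]
Otherwise, put $\lambda_l=N^{1/6}$. Then $1\le\lambda_l\le Q^8$. For a solution $\xi$ of the linearized equations, the variables $p_l=\lambda_l^{1/2}\xi_l$ and $q_l=\lambda_l^{-1/2}\dot\xi_l$ obey
\begin{align*}
\dot p_l&=\lambda_lq_l+\frac{\dot\lambda_l}{2\lambda_l}p_l,\\
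\dot q_l&=-\frac{\dot\lambda_l}{2\lambda_l}q_l+\frac1N\sum_{l'\ne l}\nabla K(x_l-x_{l'})\Big(\frac{p_l}{\lambda_l}-\frac{p_{l'}}{\sqrt{\lambda_l\lambda_{l'}}}\Big).
\end{align*}
Write the matrix of this system as $B_0+B_1$, where $B_0(p,q)=(N^{1/6}q,0)$. Each particle and each pair contributes to $B_1$ a matrix of bounded rank. Its trace norm therefore satisfies
\begin{equation}\label{trace}
\|B_1\|_1\le C\sum_l\Big(\lambda_l-N^{1/6}+\frac{|\dot\lambda_l|}{\lambda_l}\Big)
+C\sum_{l\ne l'}\frac{1}{N|x_l-x_{l'}|^3\min\{\lambda_l,\lambda_{l'}\}} .
\end{equation}

We integrate this over $[0,T]$. The first sum has $2M$ nonzero terms. Each gives $O(\log Q)$, because $\lambda_l$ is unimodal and
\[
\int\frac{Q^3\,dt}{|y_j^0|}=\int\frac{ds}{(s^2+\beta^2)^{1/2}}\le C\log Q .
\]
In the second sum, there are three kinds of pairs.
\begin{itemize}
\item By (\ref{load}) and (\ref{shadow}), the pairs of slow particles give at most $CSMN^{-1/6}=CMN^\sigma$ in total.
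\item By (iii), each colliding pair gives at most $CN^{-1}Q^{-6}\int(s^2+\beta^2)^{-1}ds\le CQ^{-2}$.
\item By (\ref{sep}), the remaining pairs give at most $CN^{16}/Q$ in total.
\end{itemize}
Hence $\int_0^T\|B_1\|_1\,dt\le CM\log Q$.

We now append $6M$ memory coordinates, which are initially zero and are not changed by the flow. At time $t_j$, we add to the $j$th block of six of them the variation of $F_j$. This operation is the identity plus a map of rank six and norm at most $Q^5$. At most six of its singular values exceed one, so it increases volumes of any dimension by a factor of at most $Q^{31}$.

Consider the $6M$ tangent vectors obtained by differentiating in the components of $\alpha$. Initially, they span a parallelepiped of $6M$-dimensional volume at most $Q^{CM}$. Between the times $t_j$, the logarithmic derivative of this volume is ${\rm tr}(\Pi(B_0+B_1))$, where $\Pi$ is the orthogonal projection onto their span. It is thus at most $6MN^{1/6}+\|B_1\|_1$. At time $T$, the volume is therefore still at most $Q^{CM}$. The projection of the parallelepiped onto the memory coordinates has volume $|\det DF(\alpha)|$, which proves (\ref{jac}).

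\end{document}
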